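\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{question}[lem]{Question}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
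\end{center}
\begin{center}
\Large SYMBOLIC POWERS AND EXCESS INTERSECTIONS IN ARBITRARY CHARACTERISTIC

\bigskip
\normalsize\textsc{Abstract}
\end{center}

\footnotesize
Let $\p$ and $\q$ be primes of complementary dimension in a regular local
ring $(R,\m)$, with $\p+\q$ primary to $\m$. We show that
$\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$, whether or not $R$ contains a
field. This settles conjectures of Kurano--Roberts and Sather-Wagstaff.
It is the first case of a sharp bound on the failure of Serre's dimension
inequality in a singular local ring. For example, if $(A,\n)$ is excellent
and Cohen--Macaulay, and $P,Q$ are primes with $\sqrt{P+Q}=\n$, then
$\dim(A/P)+\dim(A/Q)\leq\dim(A)+\max\{0,\,e(A)-e(A_P)-e(A_Q)+1\}$.

\normalsize
\section{Introduction} \label{sec:intro}

Consider two subvarieties $Y$ and $Z$ of a regular scheme that have
complementary dimensions and meet at an isolated point. Suppose that a
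function $f$ vanishes to order $m$ along $Y$ and to order $n$ along $Z$.
Over a field, Sather-Wagstaff~\cite{sw} showed that $f$ vanishes to order
at least $m+n$ at that point. The reason is that the hypersurface $f=0$ is
formally a branched cover of a smooth germ, with as many sheets as the
order of $f$. The images of $Y$ and $Z$ are too large to meet only at the
origin, so some other fiber contains a point of each. These two points
use up at least $m+n$ sheets. In mixed characteristic there may be no
such cover.

\begin{ex} \label{ex:mixed}
Let $f=p^mX^n$ with $m,n\geq1$, and let $A=\mathbb{Z}_p[\![X]\!]/(f)$.
If $A$ were module-finite over a regular local subring, that subring would
embed in both $\mathbb{F}_p[\![X]\!]$ and $\mathbb{Z}_p$, which is
impossible. The parameter $x=X-p$ nevertheless has something like fibers.
Let $O$ be a complete perfect valuation ring of rank one and
characteristic $p$, and let $a\in O$ be a nonzero nonunit. Substituting
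the Teichm\"uller element $[a]$ for $x$ turns $f$ into the Witt vector
$p^m(p+[a])^n$. It has $m+n$ prime factors in $W(O)$, of which $m$ come
from one component of $\spec(A)$ and $n$ from the other.
\end{ex}

The two subvarieties above exceed Serre's bound
$\dim(Y)+\dim(Z)\leq\dim(A)$ by exactly one inside the hypersurface
$\spec(A)$. In other singular rings the excess can be larger.

\begin{ex} \label{ex:segre}
Let $A$ be the completion at the origin of the coordinate ring of the
$2\times(c+1)$ matrices of rank at most one over a field, where $c\geq1$.
This is a normal Cohen--Macaulay domain of dimension $c+2$ and
Hilbert--Samuel multiplicity $e(A)=c+1$. The two rows generate primes $P$
and $Q$ whose sum is the maximal ideal, and $e(A_P)=e(A_Q)=1$. Here
$\dim(A/P)+\dim(A/Q)=\dim(A)+c$, so each further unit of excess costs one
unit of multiplicity.
\end{ex}

\begin{question} \label{question}
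Do orders of vanishing add in mixed characteristic? More generally, what
is the best bound for $\dim(A/P)+\dim(A/Q)-\dim(A)$ in terms of $e(A)$,
$e(A_P)$ and $e(A_Q)$?
\end{question}

We answer both parts, after recalling the history of the first.
Serre~\cite{serre} proved his dimension inequality for all regular local
rings, and conjectured that the intersection multiplicity is positive when
it is an equality. Kurano and Roberts~\cite{kr} were led from this
Positivity Conjecture to statement (SP-1) below. The full list is
Conjecture~1.6 of~\cite{sw}.

\begin{conj} \label{conj:all}
Suppose that $\p,\q$ are primes of a regular local ring $(R,\m)$ with
$\sqrt{\p+\q}=\m$ and $\dim(R/\p)+\dim(R/\q)=\dim(R)$. For $m,n\geq1$,
\begin{description}
\item[(SP-1)] $\p^{(m)}\cap\q\subseteq\m^{m+1}$;
\item[(SP-2)] $\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$.
\end{description}
Suppose that $P,Q$ are primes of a quasi-unmixed local ring $(A,\n)$ with
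$\sqrt{P+Q}=\n$. Either of the following implies
$\dim(A/P)+\dim(A/Q)\leq\dim(A)$:
\begin{description}
\item[(ID-1)] $e(A)=e(A_P)$, with $A/P$ analytically unramified;
\item[(ID-2)] $e(A)<e(A_P)+e(A_Q)$, with $A/P$ and $A/Q$ analytically
unramified.
\end{description}
\end{conj}

For rings containing a field, (SP-1) is proved in~\cite{kr} and all four
statements in~\cite{sw}. The latter paper also treats some cases of mixed
characteristic, notably (ID-2) when $p$ belongs to a system of parameters
generating a reduction of $\n$. In~\cite{sw2} the conjectures are reduced
to unramified regular local rings and their hypersurfaces. The Positivity
Conjecture was proved in 2026 by OpenAI~\cite{oai:pos}, with further
proofs by Ma~\cite{ma} and Lau~\cite{lau}. By a theorem of~\cite{kr} it
yields (SP-1) for ramified rings. As far as we know, (SP-1) in unramified
mixed characteristic has remained open, as have the other three statements
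in mixed characteristic. We prove all four, without using positivity.

\bigskip
\noindent\textbf{Theorem~\ref{thm:powers}}
\textit{In any regular local ring $(R,\m)$, primes $\p,\q$ with
$\sqrt{\p+\q}=\m$ and $\dim(R/\p)+\dim(R/\q)=\dim(R)$ satisfy
$\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$ for all $m,n\geq1$.}

\bigskip

This comes from the following answer to the second part of
Question~\ref{question}.

\bigskip
\noindent\textbf{Theorem~\ref{thm:main}}
\textit{Let $(A,\n)$ be a local ring of dimension $d$ that is formally
connected in codimension $h\geq1$. Let $P,Q$ be primes with
$\sqrt{P+Q}=\n$ and $\Ht(P)+\dim(A/P)=\Ht(Q)+\dim(A/Q)=d$, and assume that
$A/P$ and $A/Q$ are analytically unramified. Then}
\[ \dim(A/P)+\dim(A/Q)\leq d+h\cdot\max\{0,\,e(A)-e(A_P)-e(A_Q)+1\}. \]

\medskip

Formal connectedness is defined in Section~\ref{sec:main}. It excludes no
ring, since $h=\max\{1,d\}$ is always allowed. One may take $h=1$ when $A$
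is Cohen--Macaulay, or is a complete domain with algebraically closed
residue field. Conjecture (ID-2) concerns the case where the maximum is
zero. The remaining cases appear to be new even over a field. The bound is
attained for every $h$ and all multiplicities that make the maximum
positive; see Proposition~\ref{prop:sharp}.

The proof keeps the count of sheets from~\cite{sw}, but performs it in the
fibers of Example~\ref{ex:mixed}. Treating a Witt vector as a function of
the variable $p$, and counting its zeros, is the point of view of Fargues
and Fontaine~\cite{ff}. We find a fiber meeting both subvarieties by
intersecting the tilts of their absolute integral closures. Ma~\cite{ma}
also uses Witt vectors of tilts to carry out a reduction to the diagonal
in mixed characteristic. For the sharp bound we need more points in the
same fiber. In residual characteristic zero we get them from
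Grothendieck's connectedness theorem, in the manner of Gaffney and
Lazarsfeld~\cite{gl}. In residual characteristic $p$ we prove an algebraic
analogue of the Poincar\'e--Miranda intermediate value theorem, modeled on
the cup product argument of Lusternik--Schnirelmann theory.

A word on the hypotheses is in order. The condition on heights holds in
every equidimensional catenary local ring. Thus quasi-unmixedness, that is,
equidimensionality of the completion, is more than (ID-1) and (ID-2) need;
this point was left undecided in~\cite{sw}. The example
$k[\![X,Y,Z]\!]/(XY,XZ)$ given there shows that the condition on heights
cannot be dropped. A local ring is analytically unramified when its
completion is reduced, which is automatic for excellent domains. This
hypothesis is removed by the recently announced proof of Lech's
conjecture~\cite{oai:lech}; see Corollary~\ref{cor:lech}. Nothing else
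below depends on that preprint.

\section{The Main Results} \label{sec:main}

The local rings $A$, $R$ and $D$ below, with or without decorations
$'$ and $*$, are Noetherian. The completion of $A$ is $A^*$, and
$\kappa(\s)$ is the residue field at a prime $\s$.

Write $A^*=R/J$ with $(R,\m)$ a complete regular local ring. There is a
flat local map from $R$ to a complete local ring $R'$ with maximal ideal
$\m R'$ and algebraically closed residue field
\cite[$0_{\mathrm{III}}$, 10.3.1]{ega}; the ring $R'$ is regular. We call
$A'=R'/JR'$ a \textit{geometric completion} of $A$. Let $d=\dim(A)$ and
$h\geq1$. We say that $A$ is \textit{formally connected in codimension $h$}
if, for some such $A'$, any two primes $K$ with $\dim(A'/K)=d$ are the ends
of a sequence $K_0,\ldots,K_s$ of such primes with
$\dim(A'/(K_{i-1}+K_i))\geq d-h$ for all $i$. For Cohen--Macaulay rings
this holds with $h=1$, by Hartshorne~\cite{hartshorne}.

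A ring of characteristic $p$ is \textit{perfect} if its Frobenius map is
bijective. The letter $O$ always denotes the valuation ring of an
algebraically closed field of characteristic $p$ that is complete for a
nontrivial nonarchimedean absolute value. If $\phi$ is a homomorphism to
the valuation ring of a valued field and $I$ is a finitely generated ideal,
then $|\phi(I)|$ is the largest value of $|\phi|$ on $I$. It is attained
on any generating set.

We rely on the following known results.

\begin{enumerate}
\item The Associativity Formula says that
$e(I,M)=\sum_K\ell(M_K)e(I,A/K)$, summed over the primes $K$ in the support
of $M$ with $\dim(A/K)=\dim(M)$. A flat local map whose closed fiber is a
field preserves multiplicity. If $(R,\m)$ is regular and $0\neq f\in\m$,
then $e(R/fR)$ is the $\m$-adic order of $f$. If $A$ has infinite residue
field, then some system of parameters $x_1,\ldots,x_d$ satisfies
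$e((x_1,\ldots,x_d),A)=e(A)$. See~\cite[Chapter 4]{bh}.

\item If $A$ is complete and equidimensional and $P\subseteq S$ are primes,
then $e(A_P)\leq e(A_S)$ \cite[(40.1)]{nagata}.

\item If $A\to A'$ is flat and local, and its closed fiber is an Artinian
complete intersection, then $e(A)\leq e(A')$ \cite{lech}.

\item Let $k$ be algebraically closed, let $D,D'$ be domains that are
module-finite algebras over $R=k[\![X_1,\ldots,X_d]\!]$, and put
$t=\dim(D)+\dim(D')-d$. Every component of $\spec(D\otimes_RD')$ has
dimension at least $t$. Any two are joined by a chain of components in
which neighbors meet in dimension at least $t-1$. Indeed,
$D\widehat\otimes_kD'$ is a complete local domain of dimension $t+d$
\cite[IV, \S7.5]{ega}, and $D\otimes_RD'$ is its quotient by $d$ elements.
So Krull's height theorem and Grothendieck's connectedness theorem
\cite[XIII, 2.1]{sga} apply.

\item If $E',E''$ are perfect algebras over a perfect ring $E$, then
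$E'\otimes_EE''$ is perfect and $\tor_i^E(E',E'')=0$ for $i>0$
\cite[Lemma 3.16]{bs}.

\item The ring of Witt vectors $W(O)$ is a domain, and it is
$(p,[t])$-adically complete for each nonzero nonunit $t\in O$. For a
nonunit $\varpi\in O$, the ring
\[ O_\varpi=W(O)/(p-[\varpi]) \]
is the valuation ring of a complete valued field. Each of its elements is
the class of some $[a]$, and has absolute value $|a|$. In particular
$p-[\varpi]$ is a prime element, and $O_0=O$.
See~\cite[\S\S1.4, 2.2]{ff}.

\item Let $D$ be a complete local domain whose residue field $k$ is
algebraically closed of characteristic $p$. Let $D^+$ be its integral
closure in an algebraic closure of its fraction field; this ring has a
unique maximal ideal, with residue field $k$. The \textit{tilt}
$D^\flat=\varprojlim D^+/pD^+$, formed along Frobenius, is a perfect
$k$-algebra. A compatible system of roots $f,f^{1/p},f^{1/p^2},\ldots$ in
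$D^+$ defines an element $f^\flat\in D^\flat$. The ring $D^\flat$ is
$p^\flat$-adically complete, and $D^\flat/p^\flat D^\flat=D^+/pD^+$. There
is a $W(k)$-algebra isomorphism from $W(D^\flat)/(p-[p^\flat])$ to the
$p$-adic completion of $D^+$ that sends $[f^\flat]$ to $f$. If $p\neq0$ in
$D$, then $p^\flat$ is a nonzerodivisor. If $p=0$ in $D$, then
$D^\flat=D^+$ and $p^\flat=0$. See~\cite[\S3]{bms}.

\item Let $(D,\n)$ be as in 7. If $p=0$ in $D$, then $H^i_\n(D^+)=0$ for
$i<\dim(D)$, by Hochster and Huneke~\cite{hh}. Otherwise
$H^i_\n(D^+/pD^+)=0$ for $i<\dim(D)-1$, by Bhatt~\cite{bhatt}.
\end{enumerate}

For Conjecture~\ref{conj:all} alone, the monomial theorem can replace
property~8 and Lemma~\ref{lem:ivt}; see Proposition~\ref{prop:short}.

Until Theorem~\ref{thm:main}, let $(A,\n)$ be complete and equidimensional
of dimension $d\geq1$, with algebraically closed residue field $k$. Fix
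parameters $x_1,\ldots,x_d$ as in property~1. The first lemma is a variant
of the computation in \cite[Lemma 2.1]{sw}.

\begin{lem} \label{lem:sheets}
Let $R\to A$ be a module-finite local map, and let $R\to E$ be a map to a
domain, with kernel $\s$. If $\phi_1,\ldots,\phi_s\colon A\to E$ are
distinct $R$-algebra maps and $s\geq1$, then
$e(\s R_\s,A_\s)\geq\sum_ie(A_{\ker\phi_i})$.
\end{lem}

\begin{proof}
All primes $S$ of $A$ lying over $\s$ have the same height
$d-\dim(R/\s)$. Computing the length of $A_\s/\s^nA_\s$ one maximal ideal
at a time therefore gives
\[ e(\s R_\s,A_\s)=\sum_S[\kappa(S):\kappa(\s)]\,e(\s A_S,A_S)
   \geq\sum_S[\kappa(S):\kappa(\s)]\,e(A_S). \]
The maps $\phi_i$ with kernel $S$ give distinct $\kappa(\s)$-embeddings of
$\kappa(S)$ in the fraction field of $E$. Hence there are at most
$[\kappa(S):\kappa(\s)]$ of them.
\end{proof}

In the next four lemmas $k$ has characteristic $p>0$. Put $V=W(k)$, so that
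$A$ is canonically a $V$-algebra. We do not require $V\to A$ to be
injective. The following lemma takes the place of a branched cover of
degree $e(A)$.

\begin{lem} \label{lem:count}
Fix an embedding $k\to O$ and nonunits $a_1,\ldots,a_d\in O$. For
$i=1,\ldots,s$ let $\phi_i\colon A\to O_{\varpi_i}$ be a $V$-algebra map
with $\phi_i(x_l)=[a_l]$ for all $l$. If the functions $|\phi_i|$ on $A$
are pairwise distinct, then
\[ \sum_{i=1}^se(A_{\ker\phi_i})\leq e(A). \]
\end{lem}

\begin{proof}
Make $A$ a finite module over $R=V[\![X_1,\ldots,X_d]\!]$ by
$X_l\mapsto x_l$. Since $A$ is equidimensional of dimension $\dim(R)-1$,
the minimal primes of its support are principal, say
$g_1R,\ldots,g_tR$. Let $\ell_j$ be the length of $A$ at $g_jR$, and put
$g=\prod_jg_j^{\ell_j}$. The $R$-modules $A$ and $R/gR$ have the same
support and the same lengths at its generic points. By the Associativity
Formula they have the same multiplicities, also after localization. As
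$R/gR$ is Cohen--Macaulay and $R$ has residue field $k$, we get
\begin{equation} \label{eqn:degree}
e(A)=e((X_1,\ldots,X_d),R/gR)=\ell(V/g(0)V).
\end{equation}

By property 6 there is a continuous $V$-algebra map $\psi\colon R\to W(O)$
with $\psi(X_l)=[a_l]$. Put $\xi_i=p-[\varpi_i]$. The two maps
$R\to O_{\varpi_i}$ induced by $\psi$ and by $\phi_i$ agree on
polynomials. They are therefore equal, because $O_{\varpi_i}$ is separated
for the $([a_1],\ldots,[a_d])$-adic topology.

Group the indices $i$ according to the ideal $\xi_iW(O)$. Consider one
group, with ideal $\xi W(O)$, where $\xi$ is one of the $\xi_i$. Let
$\s=\psi^{-1}(\xi W(O))$, and let $\nu(\xi)$ be the order of $g$ in the
regular local ring $R_\s$. The $\phi_i$ in this group are distinct
$R$-algebra maps to the domain $W(O)/\xi W(O)$, so Lemma~\ref{lem:sheets}
gives
\[ \nu(\xi)=e(R_\s/gR_\s)=e(\s R_\s,A_\s)
   \geq\sum_{i\text{ in the group}}e(A_{\ker\phi_i}). \]
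Choose $u\in R\smallsetminus\s$ with $ug\in\s^{\nu(\xi)}$. Then
$\xi^{\nu(\xi)}$ divides $\psi(u)\psi(g)$, and the prime element $\xi$ does
not divide $\psi(u)$. So $\xi^{\nu(\xi)}$ divides $\psi(g)$.

Different groups give nonassociate prime elements of a domain. Hence
$\prod_\xi\xi^{\nu(\xi)}$ divides $\psi(g)$. Let $k'$ be the residue field
of $O$. The map $W(O)\to W(k')$ sends each $\xi$ to $p$ and sends $\psi(g)$
to $g(0)$. Since $p$ is a uniformizer of both $V$ and $W(k')$,
equation~(\ref{eqn:degree}) shows that $\sum_\xi\nu(\xi)\leq e(A)$.
\end{proof}

To produce such maps $\phi_i$ we work with perfect algebras over
\[ \Lambda=k[X_1^{1/p^\infty},\ldots,X_d^{1/p^\infty}]. \]
Let $\fa=(X_1,\ldots,X_d)\Lambda$ and $\fr=\sqrt\fa$, so that
$\Lambda/\fr=k$. If $E$ is a perfect $\Lambda$-algebra, then $\fr E$ is
closed under $p$th roots, so $\fr E=\sqrt{\fa E}$. A \textit{point} of $E$
is a ring map $\gamma\colon E\to O$, for some $O$, such that
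$0<|\gamma(\fa E)|<1$.

Let $\check C$ be the augmented \v{C}ech complex of $\Lambda$ on
$X_1,\ldots,X_d$. On the derived category of any $\Lambda$-algebra define
\[ \Gamma M=\check C\otimes_\Lambda M,\qquad
   \Theta M=\Gamma(\fr\Lt_\Lambda M). \]
The cohomology of $\Gamma M$ is written $H^i_\fa(M)$, and we set
$\depth(M)=\inf\{i:H^i_\fa(M)\neq0\}$. Tensoring with $\fr$ is a device
from almost ring theory. Property~5 gives $\fr\Lt_\Lambda E\cong\fr E$ for
perfect $E$. In particular $\fr\Lt_\Lambda k=0$, and so
$\fr\Lt_\Lambda\fr\cong\fr$. Also
$\check C\otimes_\Lambda\check C\simeq\check C$. For complexes over a
$\Lambda$-algebra $T$ we thus have natural isomorphisms
\begin{equation} \label{eqn:tensor}
\Gamma M\Lt_T\Gamma M'\cong\Gamma(M\Lt_TM'),\qquad
\Theta M\Lt_T\Theta M'\cong\Theta(M\Lt_TM').
\end{equation}

\begin{lem} \label{lem:points}
Let $E$ and $E'$ be perfect $\Lambda$-algebras.
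\begin{enumerate}
\item[(a)] Let $\s\subseteq\ft$ be primes of $E$, and let $\fb$ be a
finitely generated ideal contained in $\ft$ but not in $\s$. Then some map
$\gamma\colon E\to O$ satisfies $\gamma(\s)=0$ and $0<|\gamma(\fb)|<1$.
\item[(b)] If $E$ has no points, then $\Theta E=0$.
\item[(c)] $\depth(E\otimes_\Lambda E')\geq\depth(E)+\depth(E')-d$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take a valuation ring $U$ dominating $(E/\s)_\ft$. Then $\fb U=tU$ for
a nonzero nonunit $t$. The localization of $U/\bigcap_nt^nU$ at
$\sqrt{tU}$ is a valuation ring of rank one in which $t$ is still a nonzero
nonunit. Complete its fraction field, and pass to a completed algebraic
closure.

(b) Localize $\Theta E=\check C\otimes_\Lambda\fr E$ at a prime $\ft$ of
$E$. If $\fa E\not\subseteq\ft$, the \v{C}ech complex becomes contractible.
Otherwise, by (a), every prime inside $\ft$ contains $\fa E$. Then
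$\fr E_\ft=0$, because $E$ is reduced.

(c) By property 5 and (\ref{eqn:tensor}),
$\Gamma(E\otimes_\Lambda E')\cong\Gamma E\Lt_\Lambda\Gamma E'$. Moreover
$\tor_i^\Lambda=0$ for $i>d$, since $\Lambda$ is a filtered union of
polynomial rings in $d$ variables.
\end{proof}

\begin{lem} \label{lem:tilt}
Let $D$ be the quotient of $A$ by a prime. For each $f\in A$ choose
compatible $p$-power roots of its image in $D^+$, and make $D^\flat$ a
$\Lambda$-algebra by $X_l\mapsto x_l^\flat$.
\begin{enumerate}
\item[(a)] $D^\flat/\fr D^\flat=k$ and $p^\flat\in\fr D^\flat$.
\item[(b)] A point $\gamma\colon D^\flat\to O$ induces a $V$-algebra map
$\gamma^\sharp\colon A\to D\to O_\varpi$, where $\varpi=\gamma(p^\flat)$,
such that $\gamma^\sharp(f)=[\gamma(f^\flat)]$ for all $f\in A$.
\item[(c)] $\depth(D^\flat)\geq\dim(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\colon D^\flat\to O$ be any map for which
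$\varpi=\gamma(p^\flat)$ is a nonunit. Using property~7, define
$\gamma^\sharp$ to be the composite
\[ A\to D\to W(D^\flat)/(p-[p^\flat])\xrightarrow{\ W(\gamma)\ }O_\varpi. \]
It satisfies the formula in (b). So (b) follows from (a), which shows that
$\varpi$ is a nonunit whenever $\gamma$ is a point.

By property 7, $D^\flat$ has a unique maximal ideal, this ideal is the
radical of $(p^\flat,x_1^\flat,\ldots,x_d^\flat)$, and the residue field is
$k$. Suppose that a prime contains $\fa D^\flat$ but not $p^\flat$.
Lemma~\ref{lem:points}(a) then gives a map $\gamma$ with
$\gamma(x_l^\flat)=0$ for all $l$ and $0<|\varpi|<1$. The kernel of
$\gamma^\sharp$ is a prime of $A$ that contains $x_1,\ldots,x_d$ but not
$p$. This is impossible, and (a) follows.

If $p=0$ in $D$, then (c) is property 8. Otherwise there are exact
sequences
\[ H^{i-1}_\n(D^+/pD^+)\to H^i_\fa(D^\flat)
   \xrightarrow{\ p^\flat\ }H^i_\fa(D^\flat), \]
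whose first term vanishes for $i<\dim(D)$. By (a), each element of
$H^i_\fa(D^\flat)$ is killed by a power of $p^\flat$. This proves (c).
\end{proof}

We come to the intermediate value theorem. Think of $\sigma$ and $\tau$
below as two sections of a family. The ratio $|I_j|/|J_j|$ is $0$ on the
first and $\infty$ on the second. The conclusion is that there is a single
fiber in which each of these ratios takes the value $1$.

\begin{lem} \label{lem:ivt}
Let $T$ be a perfect $\Lambda$-algebra with $T/\fr T=k$, let $C$ be a
perfect $T$-algebra, and let $\sigma,\tau\colon C\to T$ be $T$-algebra maps
that agree modulo $\fr T$. Let $r\geq0$, and let $I_j,J_j$ be finitely
generated ideals of $C$ for $1\leq j\leq r$. Assume that
\begin{enumerate}
\item[(i)] $\sigma(I_j)=0$ and $\tau(J_j)=0$ for each $j$;
\item[(ii)] no point of $T$ kills one of the ideals $\sigma(J_j)$,
$\tau(I_j)$;
\item[(iii)] $\depth(C^{\otimes i})>i$ for $0\leq i\leq r$, where tensor
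powers are taken over $T$.
\end{enumerate}
Then there is a point $\gamma\colon T\to O$ with extensions
$\gamma_1,\ldots,\gamma_r\colon C\to O$ such that
$|\gamma_j(I_j)|=|\gamma_j(J_j)|$ for each $j$.
\end{lem}

\begin{proof}
All complexes to be tensored below are bounded, and their terms are finite
direct sums of perfect algebras. By property 5 their ordinary tensor
products compute the derived ones. Let $N$ be the complex of $T$-modules
$C\xrightarrow{\sigma-\tau}T$, in cohomological degrees $-1$ and $0$, and
let $\iota\colon T\to N$ be the inclusion.

Step 1. Fix $j$, and write $I=I_j$ and $J=J_j$. We construct a bounded
complex $\Omega=\Omega_j$ whose terms are finite sums of perfect
$C$-algebras $E$ with $IE=JE$.

Choose nonempty finite lists of generators of $I$ and of $J$. Let $H$ be a
polynomial ring over $\mathbb{F}_p$ with one variable for each generator,
and let $Z$ be the blowup of $\spec(H)$ at the origin. Then
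$\RG(Z,\mathcal{O}_Z)=H$. Write $Z=U\cup U'$, where $U$ is the union of the
standard charts belonging to the generators of $I$, and $U'$ is the union
of those belonging to $J$. Let $H_\infty$ and $\mathcal{O}_\infty$ be the
direct limits of $H$ and $\mathcal{O}_Z$ along Frobenius. Cohomology on $Z$
commutes with this limit, so there is a Mayer--Vietoris triangle
\[ H_\infty\to\RG(U,\mathcal{O}_\infty)\oplus\RG(U',\mathcal{O}_\infty)
   \to\RG(U\cap U',\mathcal{O}_\infty)\to. \]
Represent the three cohomology complexes by \v{C}ech complexes of finite
affine covers, and extend scalars along the map $H_\infty\to C$ given by
the generators. We obtain a triangle
\begin{equation} \label{eqn:mv}
C\xrightarrow{\ (u,u')\ }M\oplus M'\to\Omega\to
\end{equation}
in the derived category of $C$. The terms of $M$ are sums of perfect
$C$-algebras $E$ with $JE\subseteq IE$. Those of $M'$ satisfy
$IE\subseteq JE$, and those of $\Omega$ satisfy both inclusions.

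Step 2. We show that $\Theta\iota$ factors through $\Theta\Omega$ in the
derived category of $T$.

Write $\sigma^*$ for extension of scalars along $\sigma$. By (i), the terms
of $\sigma^*M$ and $\sigma^*\Omega$ are sums of perfect $T$-algebras in
which $\sigma(J)$ vanishes. These have no points, by (ii). So
$\Theta\sigma^*M=\Theta\sigma^*\Omega=0$ by Lemma~\ref{lem:points}(b), and
(\ref{eqn:mv}) shows that
$\Theta\sigma^*u'\colon\Theta T\to\Theta\sigma^*M'$ is an isomorphism.
Composing the natural map $\Theta M'\to\Theta\sigma^*M'$ with its inverse
gives
\[ \tilde\sigma\colon\Theta M'\to\Theta T\quad\text{with}\quad
   \tilde\sigma\circ\Theta u'=\Theta\sigma. \]
Symmetrically, there is $\tilde\tau\colon\Theta M\to\Theta T$ with
$\tilde\tau\circ\Theta u=\Theta\tau$. Put
\[ \lambda=(-\tilde\tau,\tilde\sigma)\colon
   \Theta M\oplus\Theta M'\to\Theta T. \]
The composite of $\lambda$ with $\Theta(u,u')$ is $\Theta(\sigma-\tau)$,
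which is killed by $\Theta\iota$. By (\ref{eqn:mv}), the map
$\Theta\iota\circ\lambda$ factors through $\Theta\Omega$. Finally, the map
$T\to C\to M'$ induces a right inverse of $\lambda$. Hence $\Theta\iota$
itself factors through $\Theta\Omega$.

Step 3. Suppose that the conclusion is false. Put $G=N^{\otimes r}$ and
$\alpha=\iota^{\otimes r}\colon T\to G$. We claim that $\Theta\alpha=0$.
If $r=0$, then $T$ has no points and $\Theta T=0$. If $r\geq1$, the terms
of $\Omega_1\otimes_T\cdots\otimes_T\Omega_r$ are sums of perfect algebras
$E_1\otimes_T\cdots\otimes_TE_r$ with $I_jE_j=J_jE_j$. A point of one of
these would supply $\gamma,\gamma_1,\ldots,\gamma_r$. So there is none, and
$\Theta(\Omega_1\otimes_T\cdots\otimes_T\Omega_r)=0$. By Step 2 and
(\ref{eqn:tensor}), $\Theta\alpha$ factors through this object, which
proves the claim.

Let $\rho\colon T\to k$ be the residue map. Since $\Gamma k=k$, there is a
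triangle
\[ \Theta T\to\Gamma T\xrightarrow{\ \Gamma\rho\ }k\to. \]
The composite $\Theta T\to\Gamma T\to\Gamma G$ factors through
$\Theta\alpha$, so it is zero. Hence $\Gamma\alpha$ factors through a
morphism $k\to\Gamma G$. The term of $G$ in degree $-i$ is a sum of copies
of $C^{\otimes i}$. By (iii), the cohomology of $\Gamma G$ lies in positive
degrees, and so every morphism $k\to\Gamma G$ is zero. Thus
$\Gamma\alpha=0$.

Because $\sigma$ and $\tau$ agree modulo $\fr T$, the map $\rho$ factors
through $\alpha$. It follows that $\Gamma\rho=0$. On the other hand
$k\Lt_\Lambda\Theta T=0$, so $k\Lt_\Lambda\Gamma\rho$ is an isomorphism
onto $k\Lt_\Lambda k=k$. This is a contradiction.
\end{proof}

We now drop the standing assumptions on $A$ and prove the dimension
inequality.

\begin{thm} \label{thm:main}
Let $(A,\n)$ be a local ring of dimension $d$ that is formally connected in
codimension $h\geq1$. Let $P,Q$ be primes with $\sqrt{P+Q}=\n$ and
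$\Ht(P)+\dim(A/P)=\Ht(Q)+\dim(A/Q)=d$, and assume that $A/P$ and $A/Q$ are
analytically unramified. Then
\[ \dim(A/P)+\dim(A/Q)\leq d+h\cdot\max\{0,\,e(A)-e(A_P)-e(A_Q)+1\}. \]
\end{thm}

\begin{proof}
Put $c=\dim(A/P)+\dim(A/Q)-d$. We prove that, for every integer $r\geq0$,
\begin{equation} \label{eqn:goal}
c>rh\quad\text{implies}\quad e(A)\geq e(A_P)+e(A_Q)+r.
\end{equation}
The theorem follows by taking $r$ to be the maximum in its statement.
Assume that $c>rh$. In particular $d\geq1$.

Step 1. We reduce to a complete ring with algebraically closed residue
field. Let $A^*=R/J$, and let $A'=R'/JR'$ be a geometric completion with
the required connectedness. Then $\dim(A')=d$ and $e(A')=e(A)$. Choose a
prime $P'$ minimal over $PA'$ with $\dim(A'/P')=\dim(A/P)$. By flatness
$\Ht(P')=\Ht(P)$, and $P^*=P'\cap A^*$ is minimal over $PA^*$. Since $A/P$
is analytically unramified, the closed fiber of $A_P\to A^*_{P^*}$ is a
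field. Let $\p\subset R$ and $\p'\subset R'$ be the preimages of $P^*$ and
$P'$. The closed fiber of $A^*_{P^*}\to A'_{P'}$ is the Artinian ring
$R'_{\p'}/\p R'_{\p'}$. It is a complete intersection, because
$R_\p\to R'_{\p'}$ is a flat map of regular local rings. Properties 1 and 3
give
\begin{equation} \label{eqn:ascent}
e(A_P)\leq e(A'_{P'}).
\end{equation}
Choose $Q'$ in the same way. Then $P'+Q'$ is primary to the maximal ideal,
and it is enough to prove (\ref{eqn:goal}) for $A',P',Q'$.

Step 2. We reduce to an equidimensional ring. For a minimal prime
$K\subseteq P$ of the complete ring $A$ we have
$\dim(A/K)=\Ht(P/K)+\dim(A/P)$. So $\dim(A/K)=d$ exactly when
$\Ht(P/K)=\Ht(P)$, and likewise for $Q$. Let $\fb$ be the intersection of
the $d$-dimensional primary components of the zero ideal. It follows that
$\fb\subseteq P\cap Q$. By the Associativity Formula, passing to $A/\fb$
changes none of $e(A)$, $e(A_P)$, $e(A_Q)$. We may therefore adopt the
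assumptions and notation fixed before Lemma~\ref{lem:sheets}.

Step 3. Suppose that $k$ has characteristic zero. Choose a coefficient
field, and let $R=k[\![x_1,\ldots,x_d]\!]\subseteq A$, so that
$\rank_R(A)=e(A)$. For a domain $D$ that is a module-finite $R$-algebra,
let $\Sigma(D)$ be the finite set of $R$-algebra maps $A\to D$. Each of
these has a graph, which is a closed subscheme of $\spec(A\otimes_RD)$
isomorphic to $\spec(D)$. Say that $D$ \textit{splits} $A$ if the graphs
cover $\spec(A\otimes_RD)$. In that case every quotient domain $D'$ of $D$
splits $A$, and $\Sigma(D)\to\Sigma(D')$ is surjective.

By property 4, the ring $A/P\otimes_RA/Q$ has a quotient domain of
dimension at least $c$. Choose monic equations over $R$ for finitely many
generators of $A$. Adjoin all their roots to this domain, inside an
algebraic closure of its fraction field, and call the result $D$. By
property~4 again, every minimal prime of $A\otimes_RD$ contracts to zero in
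$D$. The quotient by such a prime is a domain generated over $D$ by roots
of polynomials that split in $D$, so it equals $D$. Thus $D$ splits $A$.
The set $\Sigma(D)$ contains a map killing $P$ and a map killing $Q$. They
are distinct, since a map killing $P+Q$ forces $\dim(D)=0$.

We claim that whenever $D$ splits $A$ and $|\Sigma(D)|\geq2$, two distinct
graphs meet in dimension at least $\dim(D)-h$. For a minimal prime $K$ of
$A$, the components of $\spec(A/K\otimes_RD)$ have dimension $\dim(D)$, so
they are graphs; and every graph arises in this way. If some $K$ gives more
than one component, then property~4 proves the claim. Otherwise each $K$
determines a single graph. By connectedness there are minimal primes $K,K'$
with different graphs and a prime $L\supseteq K+K'$ with
$\dim(A/L)\geq d-h$. Both graphs contain the underlying set of
$\spec(A/L\otimes_RD)$, which has dimension at least $\dim(D)-h$. The claim
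follows.

Let $s=|\Sigma(D)|$. By the claim, we can pass to a quotient domain that
has fewer maps, at a loss of at most $h$ in dimension. After at most $s-1$
such steps only one map remains. It kills $P+Q$, so the dimension has
dropped to zero. Hence $rh<c\leq\dim(D)\leq(s-1)h$, that is, $s\geq r+2$.
With $\s=\ker(R\to D)$, Lemma~\ref{lem:sheets} and property~2 now give
\[ e(A)=\rank_R(A)=e(\s R_\s,A_\s)\geq e(A_P)+e(A_Q)+r. \]

Step 4. Suppose that $k$ has characteristic $p>0$. We construct the data of
Lemma~\ref{lem:ivt}. Choose minimal primes $K_0,\ldots,K_s$ with
$K_0\subseteq P$ and $K_s\subseteq Q$, and primes
$L_i\supseteq K_{i-1}+K_i$ with $\dim(A/L_i)\geq d-h$. They give a zigzag of
surjections
\[ A/P\leftarrow A/K_0\to A/L_1\leftarrow A/K_1\to\cdots
   \leftarrow A/K_s\to A/Q. \]
Each arrow $D\to D'$ extends to a surjection $D^+\to(D')^+$, because the
quotient of $D^+$ by a prime lying over the kernel is an absolute integral
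closure of $D'$. The kernel of this extension is closed under taking $p$th
roots. So Frobenius is surjective on the kernel of
$D^+/pD^+\to(D')^+/p(D')^+$, and therefore $D^\flat\to(D')^\flat$ is
surjective too.

For $f\in D^+$ the polynomial $Y^p-f$ splits over $D^+$. Hence every $p$th
root of the image of $f$ lifts to a $p$th root of $f$. Moving along the
zigzag from left to right, we can thus choose systems of roots for each
$f\in A$ that are respected by all the arrows. The tilts then form a zigzag
of surjective $\Lambda$-algebra maps that preserve each $f^\flat$.

Let $B\subseteq\prod_i(A/K_i)^\flat$ be the subring of tuples whose
$(i-1)$st and $i$th entries have the same image in $(A/L_i)^\flat$ for all
$i$. It is a perfect $\Lambda$-algebra, and each $f\in A$ defines an
element $f^\flat\in B$. Since the arrows are surjective, so are the
projections $B\to(A/K_i)^\flat$, and the sequence
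\[ 0\to B\to\prod_{i=0}^s(A/K_i)^\flat\to\prod_{i=1}^s(A/L_i)^\flat\to0 \]
is exact. Lemma~\ref{lem:tilt}(c) gives $\depth(B)\geq d-h+1$. Put
\[ T=(A/P)^\flat\otimes_\Lambda(A/Q)^\flat,\qquad C=B\otimes_\Lambda T. \]
Let $\sigma,\tau\colon C\to T$ be the $T$-algebra maps induced by
$B\to(A/P)^\flat$ and $B\to(A/Q)^\flat$, respectively. By
Lemma~\ref{lem:tilt}(a), every tilt in the zigzag becomes $k$ modulo $\fr$.
So $T/\fr T=k$, and $\sigma$ and $\tau$ agree modulo $\fr T$.
Lemmas~\ref{lem:points}(c) and~\ref{lem:tilt}(c) give $\depth(T)\geq c$ and
\[ \depth(C^{\otimes i})\geq c-i(h-1)>i\qquad(0\leq i\leq r). \]

Write $P=(f_1,\ldots,f_u)$ and $Q=(g_1,\ldots,g_v)$, and for
$1\leq j\leq r$ set
\[ I_j=(f_1^\flat,\ldots,f_u^\flat)C,\qquad
   J_j=((g_1^\flat)^j,\ldots,(g_v^\flat)^j)C. \]
Then $\sigma(I_j)=\tau(J_j)=0$. By Lemma~\ref{lem:tilt}(b), the
restrictions of a point $\gamma$ of $T$ to the two factors induce maps
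$\phi_P$ and $\phi_Q$ on $A$, with
$|\phi_P(f)|=|\gamma\sigma(f^\flat)|$ and
$|\phi_Q(f)|=|\gamma\tau(f^\flat)|$. Neither map kills all the $x_l$, so
neither kills $P+Q$. Therefore
\begin{equation} \label{eqn:ends}
|\phi_P(P)|=0<|\phi_P(Q)|,\qquad|\phi_Q(Q)|=0<|\phi_Q(P)|.
\end{equation}
In particular $\gamma$ kills neither $\sigma(J_j)$ nor $\tau(I_j)$. All the
hypotheses of Lemma~\ref{lem:ivt} hold.

Step 5. Let $\gamma,\gamma_1,\ldots,\gamma_r$ be given by that lemma, and
let $\phi_P,\phi_Q$ be the maps attached to $\gamma$. The kernels of the
finitely many surjections $B\to(A/K_i)^\flat$ intersect in zero. So the
restriction of $\gamma_j$ to $B$ factors through one of them.
Lemma~\ref{lem:tilt}(b) gives a map $\phi_j\colon A\to O_{\varpi_j}$ with
$\phi_j(f)=[\gamma_j(f^\flat)]$, and hence
\[ |\phi_j(P)|=|\phi_j(Q)|^j. \]
Every $\gamma_j$ agrees with $\gamma$ on $\Lambda$. So
$\phi_P,\phi_Q,\phi_1,\ldots,\phi_r$ are $V$-algebra maps for one and the
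same embedding $k\to O$, and each sends $x_l$ to $[\gamma(X_l)]$.

The ideals $P+Q$ and $(x_1,\ldots,x_d)$ have the same radical, so
$0<|\phi_j(P+Q)|<1$. Thus both $|\phi_j(P)|$ and $|\phi_j(Q)|$ lie strictly
between $0$ and $1$, and the ratio of their logarithms is $j$. Together
with (\ref{eqn:ends}), this shows that our $r+2$ maps induce pairwise
distinct functions $|\phi|$ on $A$. Lemma~\ref{lem:count} and property~2
give
\[ e(A)\geq e(A_{\ker\phi_P})+e(A_{\ker\phi_Q})+r\geq e(A_P)+e(A_Q)+r. \]
This proves (\ref{eqn:goal}).
\end{proof}

\begin{cor} \label{cor:id}
Statements \emph{(ID-1)} and \emph{(ID-2)} hold for every equidimensional
catenary local ring, and in particular for every quasi-unmixed local ring.
\end{cor}

\begin{proof}
Such rings satisfy the condition on heights, so (ID-2) is contained in
Theorem~\ref{thm:main}. For (ID-1), form $A',P',Q'$ as in Step 1.
Inequality (\ref{eqn:ascent}) uses only the hypothesis on $A/P$, so
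$e(A')=e(A_P)<e(A'_{P'})+e(A'_{Q'})$. Now apply the theorem to $A'$.
\end{proof}

The passage to symbolic powers is by the hypersurface argument
of~\cite{sw}.

\begin{thm} \label{thm:powers}
In any regular local ring $(R,\m)$, primes $\p,\q$ with $\sqrt{\p+\q}=\m$
and $\dim(R/\p)+\dim(R/\q)=\dim(R)$ satisfy
$\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$ for all $m,n\geq1$.
\end{thm}

\begin{proof}
Choose a prime $\p^*$ minimal over $\p R^*$ with
$\dim(R^*/\p^*)=\dim(R/\p)$, and choose $\q^*$ likewise. Since
$\p^*\cap R=\p$, we have $\p^{(m)}\subseteq(\p^*)^{(m)}$, and similarly for
$\q$. Also $\m^{m+n}R^*\cap R=\m^{m+n}$. So we may take $R$ to be complete.

Let $0\neq f\in\p^{(m)}\cap\q^{(n)}$, and put $A=R/fR$, $P=\p A$ and
$Q=\q A$. Then $\dim(A/P)+\dim(A/Q)=\dim(A)+1$. Theorem~\ref{thm:main}
forces $e(A)\geq e(A_P)+e(A_Q)\geq m+n$. By property~1, $f\in\m^{m+n}$.
\end{proof}

As anticipated in~\cite{sw}, the statement for several primes now holds in
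every characteristic, by the induction used there.

\begin{cor} \label{cor:several}
Let $\p_1,\ldots,\p_t$ be primes of a regular ring $R$. If $\m$ is minimal
over their sum and $\Ht(\m)=\sum_i\Ht(\p_i)$, then
$\bigcap_i\p_i^{(n_i)}\subseteq\m^{(n_1+\cdots+n_t)}$ for all
$n_1,\ldots,n_t\geq1$.
\end{cor}

\begin{proof}
Localize at $\m$. The case $t=1$ is trivial. For $t\geq2$, let $\s$ be
minimal over $\p_2+\cdots+\p_t$. Serre's inequality gives
$\Ht(\s)\leq\sum_{i\geq2}\Ht(\p_i)$ and $\Ht(\m)\leq\Ht(\p_1)+\Ht(\s)$, so
both are equalities. Apply the induction hypothesis to $\s$, and then
Theorem~\ref{thm:powers} to $\p_1$ and $\s$.
\end{proof}

The main theorem of the preprint~\cite{oai:lech} is Lech's conjecture:
$e(A)\leq e(A')$ for every flat local map $A\to A'$ of Noetherian local
rings.

\begin{cor} \label{cor:lech}
Granting that theorem, Theorem~\ref{thm:main} and Corollary~\ref{cor:id}
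hold without the assumption that $A/P$ or $A/Q$ is analytically unramified.
\end{cor}

\begin{proof}
The assumption served only to prove (\ref{eqn:ascent}), and
$A_P\to A'_{P'}$ is flat and local.
\end{proof}

\section{Special Cases} \label{sec:special}

We close with two special cases: a family of rings for which
Theorem~\ref{thm:main} is an equality, and the case $r=0$ of its proof.
When the maximum in the theorem is zero, regular rings already give
equality. Example~\ref{ex:segre} gives equality for normal
Cohen--Macaulay domains with any positive excess. The following family
covers all numerical data for which the maximum is positive.

\begin{prop} \label{prop:sharp}
Let $h,m,n\geq1$ and $r\geq0$. In every characteristic, equal or mixed,
there are $A,P,Q$ as in Theorem~\ref{thm:main} with $e(A_P)=m$, $e(A_Q)=n$,
$e(A)=m+n+r$ and
\[ \dim(A/P)+\dim(A/Q)=\dim(A)+h(r+1). \]
\end{prop}

\begin{proof}
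Put $d=h(r+1)$. Let $R$ be any complete regular local ring of dimension
$2d$ with algebraically closed residue field, and let $z_1,\ldots,z_{2d}$
be a regular system of parameters. Set $y_d=z_d^n$, $y_{d+1}=z_{d+1}^m$,
and $y_l=z_l$ for all other $l$. For $0\leq i\leq r+1$ let
$F_i=\{ih+1,\ldots,ih+d\}$ and
\[ K_i=(z_l:l\notin F_i)R,\qquad J_i=(y_l:l\notin F_i)R. \]
Then $R/K_i$ is regular of dimension $d$, and $J_i$ is $K_i$-primary. The
index $d+1$ is missing only from $F_0$, and $d$ is missing only from
$F_{r+1}$. So the length of $(R/J_i)_{K_i}$ is $m$ for $i=0$, is $n$ for
$i=r+1$, and is $1$ otherwise.

Let $A=R/\bigcap_iJ_i$, $P=K_0A$ and $Q=K_{r+1}A$. The Associativity
Formula gives the stated multiplicities. Since
$\dim(R/(K_{i-1}+K_i))=d-h$, the ring $A$ is formally connected in
codimension $h$. Finally, $P+Q$ is the maximal ideal, and
$\dim(A/P)+\dim(A/Q)=2d=\dim(A)+h(r+1)$.
\end{proof}

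Conjecture~\ref{conj:all} needs only the case $r=0$ of (\ref{eqn:goal}). In
residual characteristic $p$, that case follows from (\ref{eqn:ends}) and
Lemma~\ref{lem:count} as soon as $T$ has a point. We give a second proof
that it has one, by Serre's reduction to the diagonal. In place of
property~8 and Lemma~\ref{lem:ivt} it uses the monomial theorem: if
$w_1,\ldots,w_q$ is a system of parameters of a Noetherian local ring, then
$(w_1\cdots w_q)^t\notin(w_1^{t+1},\ldots,w_q^{t+1})$ for all $t\geq0$.
This is due to Hochster~\cite{hochster} in equal characteristic, and in
general it is a form of Andr\'e's direct summand theorem~\cite{andre}.

\begin{prop} \label{prop:short}
Let $A$ be as in Lemma~\ref{lem:tilt}, and let $P,Q$ be primes with
$\dim(A/P)+\dim(A/Q)>d$. Then
$T=(A/P)^\flat\otimes_\Lambda(A/Q)^\flat$ has a point.
\end{prop}

\begin{proof}
Let $D$ be $A/P$ or $A/Q$, and let $q=\dim(D)\geq1$. We first show that
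$H^q_\fa(D^\flat)\neq0$. Choose parameters $u_1,\ldots,u_q$ of $D$, with
$u_1=p$ if $p\neq0$ in $D$. By property~7 and Lemma~\ref{lem:tilt}(a), the
$u_l^\flat$ generate an ideal with radical $\fr D^\flat$. If
$H^q_\fa(D^\flat)=0$, then for some $t$ we have
\[ (u_1^\flat\cdots u_q^\flat)^t\in
   ((u_1^\flat)^{t+1},\ldots,(u_q^\flat)^{t+1})D^\flat. \]
Choose $i$ with $p^i>t$, and put $w_l=u_l^{1/p^i}$. Projecting to the $i$th
term of the inverse limit gives
$(w_1\cdots w_q)^t\in(w_1^{t+1},\ldots,w_q^{t+1},p)D^+$, and here the
generator $p$ is redundant. This relation holds in a module-finite
extension domain of $D$, contrary to the monomial theorem.

Let $E=(A/P)^\flat\otimes_k(A/Q)^\flat$, and let $\fb$ be the ideal
generated by all $x_l^\flat\otimes1$ and $1\otimes x_l^\flat$. Its radical
$\ft$ is a maximal ideal. By the K\"unneth formula,
$H^j_\fb(E_\ft)=H^j_\fb(E)\neq0$ for $j=\dim(A/P)+\dim(A/Q)>d$. So
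$\ft E_\ft$ is not the radical of an ideal with $d$ generators. Hence some
prime $\s\subsetneq\ft$ contains the $d$ elements
$x_l^\flat\otimes1-1\otimes x_l^\flat$. The ring $T$ is the quotient of $E$
by these elements and their $p$-power roots. Thus $\s T\subsetneq\ft T$ are
primes of $T$, and $\ft T=\sqrt{\fa T}$. Lemma~\ref{lem:points}(a) provides
the point.
\end{proof}

\end{document}
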